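# Newton Polyhedra and Multilinear Exponential Sums, Uniformly over Local Fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and statements of results

Greenblatt's resolution algorithm [G1] carries the Newton polyhedron methods of real oscillatory integrals over to $p$-adic fields, with a view to exponential sums [G2]. Among its antecedents are the theorems of Phong–Stein [PS] and Phong–Stein–Sturm [PSSt] on oscillatory integral operators, where the Newton polyhedron gives the sharp decay with no nondegeneracy hypothesis. We prove these theorems over non-Archimedean fields, with constants uniform in the coefficients of the phase and in the prime. This gives an analogue for multilinear forms of Igusa's conjecture on exponential sums. In two variables it determines, up to a factor $N^\epsilon$, the norm of the matrix $(e^{2\pi iS(x,y)/N})$ for every integer polynomial $S$ and every modulus $N$.

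Let $K$ be a non-Archimedean local field with ring of integers $\mathcal O$, uniformizer $\pi$, and residue field $\mathbf F_q$ of characteristic $p$. We take $|\pi|=q^{-1}$ and give $\mathcal O$ measure 1. Let $\psi$ be an additive character of $K$ which is trivial on $\mathcal O$ but not on $\pi^{-1}\mathcal O$. A power series is *restricted* if its coefficients tend to zero. For a polynomial or restricted power series $S$ put
$$T_S(f_1,\dots,f_n)=\int_{\mathcal O^n}\psi(S(x))f_1(x_1)\cdots f_n(x_n)\,dx .$$
Throughout, $\beta=(\beta_1,\dots,\beta_n)$ satisfies
$$\beta_i\ge 0,\qquad \beta_1+\dots+\beta_n\le 1. \tag{1.1}$$
We define $r_i$ by $1/r_i=1-\beta_i$ and write $\|T_S\|_\beta$ for the norm of $T_S$ on $L^{r_1}\times\dots\times L^{r_n}$. For $n=2$ these are the norms of the corresponding operator from $L^r$ to $L^s$ with $r\le s$. The choice $\beta=(\frac12,\frac12)$ gives the $L^2$ norm.

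**Definition 1.1.** A multiindex is *mixed* if at least two of its entries are nonzero. We write $S_\alpha(a)$ for the coefficient of $x^\alpha$ in $S(a+x)$.

**Definition 1.2.** A pair $(a,t)\in\mathcal O^n\times(0,1]^n$ is *split* for $S$ if $|S_\alpha(a)|t^\alpha\le1$ for every mixed $\alpha$. Let $M_\beta(S)$ be the supremum of $t^\beta$ over all split pairs. Let $M^0_\beta(S)$ be the supremum over those for which each $t_i$ is an integer power of $q$.

By rounding the $t_i$ down and using (1.1), one sees that $M^0_\beta\le M_\beta\le qM^0_\beta$.

**Definition 1.3.** The *reduced Newton polyhedron* $N_a(S)$ is the convex hull of the orthants $\alpha+[0,\infty)^n$, over the mixed $\alpha$ with $S_\alpha(a)\ne0$. If it is nonempty and every $\beta_i>0$, we let $h_\beta(S,a)$ be the least $h$ with $h\beta\in N_a(S)$.

We work under either of two hypotheses.

**(H1)** $S$ is a polynomial of degree at most $d$, and $p>d$. Constants depend only on $n$ and $d$.

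**(H2)** $K$ has characteristic zero, and $S$ is either a polynomial of degree at most $d$ or a scalar multiple of a fixed restricted power series $S_0$. Constants depend only on $K$, $n$, and $d$ or $S_0$.

The main result is the following.

**Theorem 1.1.** Assume (H1) or (H2), and suppose that the coefficients of $S$ have absolute value at most $q^m$, where $m\ge1$ is an integer. Then
$$M^0_\beta(S)\le\|T_S\|_\beta\le Cm^nM_\beta(S).$$
If $n=2$, one may replace $M_\beta(S)$ by $M^0_\beta(S)$ on the right.

For $S\in\mathbf Z[x_1,\dots,x_n]$ let $\|T_{S,N}\|_\beta$ be the norm of the form
$$N^{-n}\sum_{x\bmod N}e^{2\pi iS(x)/N}f_1(x_1)\cdots f_n(x_n),$$
where $\mathbf Z/N\mathbf Z$ carries normalized counting measure. Theorem 1.1 has two arithmetic consequences.

**Theorem 1.2.** Suppose that $S\in\mathbf Z[x_1,\dots,x_n]$ has a mixed term and that every $\beta_i>0$. Let $h=\max_{a\in\mathbf C^n}h_\beta(S,a)$.

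**a)** There is a constant $C$ such that for all primes $p$, all $m\ge1$ and all integers $b$ prime to $p$,
$$\|T_{bS,\,p^m}\|_\beta\le Cm^np^{-m/h}.$$

**b)** For infinitely many $p$, and all $m$ divisible by a fixed integer, $\|T_{S,p^m}\|_\beta\ge p^{-m/h}$.

**c)** If $n=2$, then $\|T_{bS,N}\|_\beta\le C_\epsilon N^{-1/h+\epsilon}$ for all $\epsilon>0$, all $N$ and all $b$ prime to $N$.

**Theorem 1.3.** Let $S\in\mathbf Z[x,y]$ have degree at most $d$, and let $N\ge1$. Consider integers $a_1,a_2$ and divisors $N_1,N_2$ of $N$ such that $N$ divides every mixed coefficient of $S(a_1+N_1u,\,a_2+N_2v)$. Let $M$ be the largest value of $N_1^{-\beta_1}N_2^{-\beta_2}$ that occurs. Then
$$M\le\|T_{S,N}\|_\beta\le C_{d,\epsilon}N^\epsilon M .$$

Thus a complete bilinear sum can be large only when there is a large pair of progressions on which the phase is a function of $x$ plus a function of $y$. For convergent power series, the setting of [G1], we have the following.

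**Theorem 1.4.** Let $K$ have characteristic zero, and let $S$ be a power series converging near the origin of $K^n$ and having a mixed term. Suppose that every $\beta_i>0$, and let $h=h_\beta(S,0)$. If the integral defining $T_{\lambda S}$ is taken over a sufficiently small cube about the origin, then for large $|\lambda|$
$$c|\lambda|^{-1/h}\le\|T_{\lambda S}\|_\beta\le C|\lambda|^{-1/h}(\log|\lambda|)^n .$$
If $n=2$ and $\beta=(\frac12,\frac12)$, the logarithm can be omitted.

Over $\mathbf R$, the last assertion is the theorem of [PS]. See [R] and [G3] for smooth phases and [X] for other exponents. The range (1.1), the reduced polyhedron, and the idea of deriving multilinear bounds from bilinear ones come from [PSSt] and the related work [CCW]. Harmonic analysis modulo $N$ is developed in [HW].

Uniformity in $p$ is the content of Igusa's conjecture [I] for scalar sums; see [DS], [C], [CMN] and [NY]. A direct transcription of the real arguments does not give it, because each subdivision into smaller squares loses a power of $q$.

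The results have definite limits. Each $f_i$ is a function of one variable, and we do not obtain the sharp decay of operators with several variables on each side. Nor do we obtain sharp bounds for degenerate scalar sums. For $n\ge3$ we treat only prime power moduli, and the two sides of Theorem 1.1 may differ by a further factor of at most $q$.

The argument is organized as follows. Section 2 proves an operator van der Corput lemma whose constant does not depend on $q$. Its hardest case is a bilinear form of Weil's bound, which is the only place where étale cohomology is used. Section 3 writes the function 1 as a signed sum of indicator functions of generic parts of boxes. On each such part every mixed second derivative of $S$ has constant absolute value, and each coordinate line meets boundedly many boxes of a given shape. This exact identity takes the place of a resolution of singularities. Section 4 estimates each piece by interpolation and matches the result with a split pair by linear programming duality. Section 5 deduces Theorems 1.2–1.4.

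## 2. An operator van der Corput lemma

We begin over the residue field.

**Theorem 2.1.** Let $F\in\mathbf F_q[u,v]$ have degree at most $d<p$ and have a mixed term. Let $\chi$ be a nontrivial additive character of $\mathbf F_q$. Then the matrix $A=(\chi(F(u,v)))_{u,v\in\mathbf F_q}$ has $\ell^2$ norm at most $C_d\,q^{1/2}$.

For $F=uv$ this is Vinogradov's inequality. For general $F$, the Cauchy–Schwarz inequality and Weil's bound give only $C_d\,q^{3/4}$. Our proof adapts the exactness of the $\ell$-adic Fourier transform [KL] to other kernels, whose transforms are studied in [FKM]. We do not know a reference for the theorem itself.

For a polynomial $G$ on $\mathbf A^k$, let $\mathcal L(G)$ be the Artin–Schreier sheaf attached to $\chi$ and $G$. Cohomology is taken over $\overline{\mathbf F}_q$, with $\overline{\mathbf Q}_\ell$ coefficients and $\ell\ne p$. Besides the trace formula and base change, we use two results.

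* (Deligne [D].) The eigenvalues of Frobenius on $H^i_c(\mathbf A^k,\mathcal L(G))$ have modulus at most $q^{i/2}$.
* (Katz [K], following Bombieri.) If $\deg G\le d$, then $\sum_i\dim H^i_c(\mathbf A^k,\mathcal L(G))\le B^k$, where $B\ge1$ depends only on $d$.

**Proof of Theorem 2.1.** Let $\mathcal C$ be the class of bounded constructible complexes $\mathcal K$ on $\mathbf A^1$ such that $\mathcal H^i(\mathcal K)=0$ for $i>0$ and $\mathcal H^0(\mathcal K)$ has finite support. Define
$$\Phi(\mathcal K)=R\,\mathrm{pr}_{1!}\big(\mathrm{pr}_2^*\mathcal K\otimes\mathcal L(F)\big)[1].$$
We claim that $\Phi$ preserves $\mathcal C$.

Put $\mathcal L_u=\mathcal L(F(u,\cdot))$. The stalk of $\mathcal H^i(\Phi\mathcal K)$ at $u$ is $H_c^{i+1}(\mathbf A^1,\mathcal K\otimes\mathcal L_u)$. It is computed by a spectral sequence with terms $H^a_c(\mathbf A^1,\mathcal H^b(\mathcal K)\otimes\mathcal L_u)$. These vanish unless $a=b=0$, or $a\le2$ and $b\le-1$. Hence $\mathcal H^i(\Phi\mathcal K)=0$ for $i>0$, and the stalk of $\mathcal H^0(\Phi\mathcal K)$ at $u$ vanishes unless
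$$H^2_c(\mathbf A^1,\mathcal H^{-1}(\mathcal K)\otimes\mathcal L_u)\neq0. \tag{2.1}$$

Choose a dense open set on which $\mathcal H^{-1}(\mathcal K)$ is a local system $V$. Up to twist, the group in (2.1) is the space of coinvariants of $V\otimes\mathcal L_u$. So (2.1) forces $\mathcal L_u^{-1}$ to be one of the finitely many composition factors of $V$. Because $d<p$, the sheaves $\mathcal L_u$ and $\mathcal L_{u'}$ agree on a dense open set only if $F(u,v)-F(u',v)$ is independent of $v$. Since $F$ has a mixed term, for each $u$ this holds for at most $d$ values of $u'$. Thus (2.1) holds for only finitely many $u$, which proves the claim.

The same applies to $\Psi(\mathcal K)=R\,\mathrm{pr}_{2!}(\mathrm{pr}_1^*\mathcal K\otimes\mathcal L(-F))[1]$. Fix $u_0\in\mathbf F_q$, apply $(\Phi\Psi)^k$ to the skyscraper sheaf at $u_0$, and take the stalk at $u_0$. The result is $R\Gamma_c(\mathbf A^{2k-1},\mathcal L(G))[2k]$, where
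$$G(u_1,\dots,u_{k-1},v_1,\dots,v_k)=\sum_{l=1}^k\big(F(u_l,v_l)-F(u_{l-1},v_l)\big),\qquad u_k=u_0 .$$
By the claim, $H^i_c(\mathbf A^{2k-1},\mathcal L(G))=0$ for $i>2k$.

The sum of $\chi(G)$ over $\mathbf F_q^{2k-1}$ is the diagonal entry of $(AA^*)^k$ at $u_0$. The two quoted results bound it by $B^{2k}q^k$. Therefore
$$\|A\|^{2k}\le\operatorname{tr}(AA^*)^k\le B^{2k}q^{k+1}.$$
Taking roots and letting $k\to\infty$ gives $\|A\|\le Bq^{1/2}$. $\square$

We return to $K$. The measure of a ball $I$ equals its radius and is denoted by $|I|$. For $u\ne u'$ and $v\ne v'$ write
$$\Delta F=\frac{F(u,v)-F(u',v)-F(u,v')+F(u',v')}{(u-u')(v-v')}.$$

**Lemma 2.2.** Let $I,J$ be balls. Suppose that $|\Delta F|=\Lambda>0$ for all $u\ne u'$ in $I$ and $v\ne v'$ in $J$. Then the operator $T:L^2(J)\to L^2(I)$ with kernel $\psi(F)$ has norm at most $\Lambda^{-1/2}$.

**Proof.** The kernel of $TT^*$ is $\int_J\psi(F(u,v)-F(u',v))\,dv$. The map $v\mapsto F(u,v)-F(u',v)$ multiplies all distances by $\Lambda|u-u'|$. It therefore carries normalized measure on $J$ to normalized measure on a ball of radius $\Lambda|u-u'||J|$. So the kernel vanishes unless $|u-u'|\le(\Lambda|J|)^{-1}$, and it is always at most $|J|$ in modulus. Schur's test gives $\|TT^*\|\le\Lambda^{-1}$. $\square$

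Let $\|F\|$ denote the largest absolute value of a coefficient of $F$. It is unchanged by translations by elements of $\mathcal O^2$.

**Lemma 2.3.** Let $G\in\mathbf F_q[u,v]$ be nonzero, and let $\Omega\subset\mathcal O^2$ be the set of points whose reduction is not a zero of $G$. Suppose that $|F_{uv}|=\|F_{uv}\|=\Lambda>0$ on $\Omega$. Then the operator with kernel $1_\Omega\psi(F)$ has $L^2$ norm at most $C\Lambda^{-1/2}$ in each of the following cases.

**a)** $F$ is a polynomial of degree at most $d<p$. Here $C$ depends only on $d$ and $\deg G$.

**b)** $K$ has characteristic zero and $F$ is a restricted power series. Here $C$ depends only on $K$.

**Proof.** We begin with b). Since $|k|\ge k^{-[K:\mathbf Q_p]}$ for positive integers $k$, there is a negative power $\eta$ of $q$ such that
$$\eta^{k-1}<|k|\qquad\text{for all }k\ge2. \tag{2.2}$$
Expand $F=\sum c_{kl}(u-u_0)^k(v-v_0)^l$ about a point of $\Omega$. Then $|c_{11}|=\Lambda$ and $|kl\,c_{kl}|\le\Lambda$. On the square of side $\eta$ about this point, any other mixed term contributes at most $|c_{kl}|\eta^{k+l-2}<\Lambda$ to $\Delta F$. So Lemma 2.2 applies on that square. As $\Omega$ is a disjoint union of at most $\eta^{-2}$ such squares, b) follows.

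For a), discard the terms of $F$ that are not mixed, which does not change the operator norm. Since $p>d$ we then have $\|F\|=\Lambda$. The norm is at most 1, so we may assume $\Lambda=q^s$ with $s\ge1$. Put $H=\pi^sF$. Its reduction $\bar H$ has a mixed term.

**Case 1. $s=1$.** Let $\chi(\bar z)=\psi(z/\pi)$. The norm is $q^{-1}$ times that of the matrix $\chi(\bar H)1_{G\ne0}$. Delete the rows and columns on which $G$ restricts to the zero polynomial, as these rows and columns are zero. What remains differs from a submatrix of $(\chi(\bar H))$ in at most $\deg G$ entries of each row and column. By Theorem 2.1 and Schur's test, its norm is at most $C_dq^{1/2}+\deg G$, as required.

**Case 2. $s\ge2$.** For $(a,b)\in\mathbf F_q^2$ with $G(a,b)\ne0$, let $T_{ab}$ be the part of the operator supported on the residue square of $(a,b)$. On that square $\Delta H$ reduces to $\bar H_{uv}(a,b)\ne0$. By Lemma 2.2, $\|T_{ab}\|\le\Lambda^{-1/2}$.

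We have $T_{ab}T_{a'b'}^*=0$ unless $b=b'$. When $b=b'$, its kernel is the integral of $\psi(\pi^{-s}(H(u,v)-H(u',v)))$ over the residue class $b$. Suppose that $\bar H_v(a,b)\ne\bar H_v(a',b)$. Then $v\mapsto H(u,v)-H(u',v)$ is an isometry of this class onto a ball of radius $q^{-1}$, and the integral vanishes because $s\ge2$.

The polynomial $\bar H_v(\cdot,b)$ is not constant, since its derivative at $a$ is nonzero. So for each $(a,b)$, at most $d$ of the products $T_{ab}T^*_{a'b'}$ are nonzero. The same holds for $T^*_{ab}T_{a'b'}$ by symmetry. The Cotlar–Stein lemma now gives $\|\sum T_{ab}\|\le d\Lambda^{-1/2}$. $\square$

## 3. Subdivision according to Gauss norms

Fix $m\ge1$ and a nonzero polynomial or restricted power series $P$ in $n$ variables. Choose sets $X_1,\dots,X_n$ of representatives for $\mathcal O/\pi^m\mathcal O$ so that $P$ has no zero on the *grid* $X=X_1\times\dots\times X_n$. To do so, translate any grid by a point of $\mathcal O^n$ lying outside the zero sets of finitely many translates of $P$.

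A *box* of depth $j\in\{0,\dots,m\}^n$ is a product $R=I_1\times\dots\times I_n$ of balls in $\mathcal O$ with $|I_i|=q^{-j_i}$. We call the $i$th variable *frozen* if $j_i=m$. Put $\rho_i=0$ for frozen variables and $\rho_i=|I_i|$ for the others.

**Definition 3.1.** The *Gauss norm* of $Q$ on $R$ is $\|Q\|_R=\max_\alpha|Q_\alpha(a)|\rho^\alpha$, where $a\in R\cap X$ and $0^0=1$.

This does not depend on $a$. It is a multiplicative seminorm, it increases with $R$, and it is at least $|Q(a)|$.

**Definition 3.2.** The *generic part* $R^*$ is the set of $x\in R$ whose representative $\hat x\in X$ satisfies $|P(\hat x)|=\|P\|_R$.

For $\sigma\subset\{1,\dots,n\}$, let $R^\sigma$ be the box obtained by enlarging $I_i$ by a factor $q$ for each $i\in\sigma$. It exists when $j_i\ge1$ for all $i\in\sigma$. A *line in direction $i$* is a family of boxes of one depth in which only $I_i$ varies.

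**Lemma 3.1.** There is a $D\ge1$ such that each line in direction $i$ contains at most $D$ boxes with $\|P\|_R<\|P\|_{R^{\{i\}}}$. For a polynomial one can take $D=\max(1,\deg P)$. For a power series, $D$ depends only on $P$ up to scalar multiples.

**Proof.** Write $P=\sum_kP_kx_i^k$, where the $P_k$ involve the other variables. The fixed sides of the line define a multiplicative seminorm on series in those variables. Let $L$ be the completed fraction field of the quotient by its kernel. Then $P$ gives a nonzero restricted power series in $x_i$ over $L$.

We claim that this series is a unit times a polynomial of bounded degree $D$. This is clear if $P$ is a polynomial. In general, the ring of restricted power series is Noetherian and its ideals are closed [BGR]. By the open mapping theorem there is a $k_0$ such that
$$P_k=\sum_{l\le k_0}g_{kl}P_l,\qquad\|g_{kl}\|\le C\|P_k\|.$$
Choose $D\ge k_0$ so that $C\|P_k\|<1$ for $k>D$. In every such field $L$, the coefficients of index greater than $D$ are then strictly smaller than the largest coefficient. The claim follows from the Weierstrass preparation theorem.

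If $z_1,z_2,\dots\in\bar L$ are the roots of this polynomial, then along the line
$$\|P\|_R=c\prod_l\max(\rho_i,|a_i-z_l|),$$
where $c>0$ is independent of the position and size of $I_i$. So the norm can increase when $I_i$ is enlarged only if $|a_i-z_l|<q|I_i|$ for some $l$. Distinct balls of the line are at distance at least $q|I_i|$ from each other. Hence each root accounts for at most one ball. $\square$

**Theorem 3.2.** There are integers $c(R)$ with $|c(R)|\le2^n$ such that the following hold.

**a)** $\sum_Rc(R)1_{R^*}=1$ on $\mathcal O^n$.

**b)** Each line contains at most $2^nD$ boxes with $c(R)\ne0$.

**Proof.** Let $\epsilon_\sigma(R)=1$ if $R^\sigma$ exists and $\|P\|_{R^\sigma}=\|P\|_R$, and let $\epsilon_\sigma(R)=0$ otherwise. Define
$$c(R)=\sum_\sigma(-1)^{|\sigma|}\epsilon_\sigma(R).$$

Fix $x$, and let $R_j$ be the box of depth $j$ containing it. Put $g_j=1_{R_j^*}(x)$, and put $g_j=0$ if some $j_i=-1$. Let $e_\sigma$ be the indicator vector of $\sigma$. The inequalities $|P(\hat x)|\le\|P\|_{R_j}\le\|P\|_{R_j^\sigma}$ show that $g_{j-e_\sigma}=\epsilon_\sigma(R_j)g_j$. Telescoping in each coordinate gives
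$$\sum_jc(R_j)g_j=\sum_j\sum_\sigma(-1)^{|\sigma|}g_{j-e_\sigma}=g_{(m,\dots,m)}.$$
The right side is 1, because at depth $(m,\dots,m)$ every variable is frozen. This proves a).

Consider a line in direction $i$. If $j_i=0$ it has only one box. Otherwise, $c(R)\ne0$ implies that $\epsilon_\sigma(R)\ne\epsilon_{\sigma\cup\{i\}}(R)$ for some $\sigma$ not containing $i$. In that case $\|P\|_{R^\sigma}<\|P\|_{R^{\sigma\cup\{i\}}}$. For each such $\sigma$, the boxes $R^\sigma$ are distinct and lie in one line, so Lemma 3.1 allows at most $D$ of them. This proves b). $\square$

**Example.** Let $P=1+\pi^{-k}x_1x_2$, with $m>k+1$, and consider the boxes containing the origin. The $k+1$ boxes with $j_1+j_2=k$ have $c(R)=1$. They overlap, and the overlaps are corrected by the $k$ boxes with $j_1+j_2=k+1$ and $j_1,j_2\ge1$, which have $c(R)=-1$.

## 4. Proof of Theorem 1.1

For the lower bound, let $(a,t)$ be split, with each $t_i$ a power of $q$. Let $I_i$ be the ball of radius $t_i$ about $a_i$. On $\prod I_i$ the phase $S$ is congruent modulo $\mathcal O$ to a function of the form $\sum_iA_i(x_i)$. For $f_i=1_{I_i}\psi(-A_i)$ we get $T_S(f_1,\dots,f_n)=\prod t_i$ and $\|f_i\|_{r_i}=t_i^{1-\beta_i}$. Hence $\|T_S\|_\beta\ge t^\beta$.

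For the upper bound, write $S_{ik}=\partial_i\partial_kS$ for $i\ne k$. Apply Theorem 3.2 to the product $P$ of those $S_{ik}$, $i<k$, that are not identically zero. (An empty product is 1.) The number $D$ is then an admissible constant under either hypothesis. Let $T_R$ be the form with kernel $1_{R^*}\psi(S)$, so that
$$T_S=\sum_Rc(R)T_R. \tag{4.1}$$

**Lemma 4.1.** For every box $R$,
$$|T_R(f_1,\dots,f_n)|\le CM_\beta(S)\prod_i\|f_i\|_{L^{r_i}(I_i)}.$$
If $n=2$, the same holds with $M_\beta^0(S)$.

**Proof.** The function $\psi(S(x))$ depends only on $x$ modulo $\pi^m$. So in the kernel we may set the frozen variables equal to their grid values. Rescale each $I_i$ to $\mathcal O$, and call the resulting form $B(g_1,\dots,g_n)$.

Divide the rescaled $P$ by a coefficient of largest absolute value and reduce modulo $\pi$. The set $R^*$ becomes the set where this reduced polynomial does not vanish. By multiplicativity, on that set each factor $S_{ik}$ has absolute value $\|S_{ik}\|_R$.

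Put $\Lambda_{ik}=\max(1,\rho_i\rho_k\|S_{ik}\|_R)$. We claim that
$$|B(g_1,\dots,g_n)|\le C\Lambda_{ik}^{-1/2}\|g_i\|_2\|g_k\|_2\prod_{l\ne i,k}\|g_l\|_1. \tag{4.2}$$
This is trivial if $\Lambda_{ik}=1$. Otherwise neither variable is frozen. Fix all the other variables, and let $F(u,v)$ be the rescaled phase on the resulting slice. If the slice of $R^*$ is nonempty, it has the form $\Omega$ of Lemma 2.3, with $\deg G\le D$ under (H1). On it $|F_{uv}|=\Lambda_{ik}$, while $\|F_{uv}\|\le\Lambda_{ik}$. So Lemma 2.3 applies. Integrating in the other variables gives (4.2).

Now let $w_{ik}=w_{ki}\ge0$ satisfy
$$\sum_{k\ne i}w_{ik}\le\beta_i\qquad\text{for each }i. \tag{4.3}$$
By (1.1) we have $\sum_{i<k}2w_{ik}\le1$. Apply multilinear Riesz–Thorin interpolation, giving weight $2w_{ik}$ to (4.2) and the remaining weight to the trivial bound $|B|\le\prod\|g_l\|_1$. The resulting exponent for $g_i$ has reciprocal $1-\sum_kw_{ik}$, so it is at most $r_i$. Since $\mathcal O$ has measure 1, we may raise it to $r_i$. Undoing the scaling gives
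$$|T_R(f_1,\dots,f_n)|\le C\prod_i|I_i|^{\beta_i}\prod_{i<k}\Lambda_{ik}^{-w_{ik}}\prod_i\|f_i\|_{L^{r_i}(I_i)}. \tag{4.4}$$

By linear programming duality, the maximum of $\sum_{i<k}w_{ik}\log_q\Lambda_{ik}$ subject to (4.3) equals the minimum of $\sum_i\beta_iy_i$ subject to
$$y_i\ge0,\qquad y_i+y_k\ge\log_q\Lambda_{ik}.$$
Take optimal $w$ and $y$, and put $t_i=|I_i|q^{-y_i}$. The constant in (4.4) is then $Ct^\beta$.

It remains to compare $t$ with a split pair. Let $a\in R\cap X$ and let $\alpha$ be mixed. If $\alpha$ involves a frozen variable, then $t^\alpha\le q^{-m}$, so $|S_\alpha(a)|t^\alpha\le1$. If not, choose $i\ne k$ with $\alpha_i,\alpha_k\ge1$. Then
$$|\alpha_i\alpha_k|\,|S_\alpha(a)|\,t^\alpha\le\rho_i\rho_k\|S_{ik}\|_R\;q^{-y_i-y_k}\le1. \tag{4.5}$$
Under (H1), $|\alpha_i\alpha_k|=1$ whenever $S_\alpha(a)\ne0$, so $(a,t)$ is split. Under (H2), (4.5) and (2.2) show that $(a,\eta t)$ is split. In both cases $t^\beta\le CM_\beta(S)$.

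If $n=2$, one can take $y$ to be $(\log_q\Lambda_{12},0)$ or $(0,\log_q\Lambda_{12})$. Then each $t_i$ is a power of $q$, which gives the last assertion. $\square$

To sum the pieces, fix a depth $j$, and let $\mathcal F_j$ be the set of boxes of that depth with $c(R)\ne0$. For nonnegative sequences $b_i$, indexed by the balls of radius $q^{-j_i}$, Theorem 3.2 b) gives
$$\sum_{R\in\mathcal F_j}\prod_lb_l(I_l)\le2^nD\,\|b_i\|_{\ell^\infty}\prod_{l\ne i}\|b_l\|_{\ell^1}$$
for each $i$. The sum is also at most $\prod_l\|b_l\|_{\ell^1}$. These $n+1$ estimates correspond to the vertices of the simplex (1.1). By interpolation the sum is at most $2^nD\prod_l\|b_l\|_{\ell^{r_l}}$.

Take $b_l(I)=\|f_l\|_{L^{r_l}(I)}$, so that $\|b_l\|_{\ell^{r_l}}=\|f_l\|_{r_l}$. By Lemma 4.1, the boxes of depth $j$ contribute at most $CM_\beta(S)\prod\|f_l\|_{r_l}$ to (4.1), and likewise with $M^0_\beta(S)$ when $n=2$. There are $(m+1)^n$ depths, so the theorem is proved. $\square$

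**Example 1.** The range (1.1) cannot be enlarged along the diagonal. Let $n=2$, $p>2$, $S=\pi^{-2k}xy$ and $\beta=(b,b)$, so that $M_\beta(S)=q^{-2kb}$. The unimodular functions $f_1(x)=f_2(x)=\psi(\pi^{-2k}x^2/2)$ complete the square and give $|T_S(f_1,f_2)|=q^{-k}$. So the upper bound fails for $b>\frac12$.

**Example 2.** When $p\le d$, the constant must depend on $K$. Let $S=\pi^{-1}(xy-x^py^p)$, and let $\psi$ induce the character $\exp(2\pi i\operatorname{Tr}(\cdot)/p)$ of $\mathbf F_q$. Then $\psi(S)=1$ on $\mathcal O^2$, so the $L^2$ norm is 1. But $M_\beta(S)=q^{-1/2}$ for $\beta=(\frac12,\frac12)$.

## 5. Proofs of Theorems 1.2, 1.3 and 1.4

We use two elementary facts. First, suppose that $h\beta$ lies in the convex hull of the orthants based at the points of a finite set $A$. Then
$$t^{h\beta}\le\max_{\alpha\in A}t^\alpha\qquad\text{for }t\in(0,1]^n. \tag{5.1}$$
Second, if $h=h_\beta(S,a)$, the normal to a facet of $N_a(S)$ through $h\beta$ gives a rational vector $\gamma$ with nonnegative entries such that
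$$\gamma\cdot\alpha\ge1\ \text{ on }N_a(S),\qquad\gamma\cdot\beta=1/h. \tag{5.2}$$

For $K=\mathbf Q_p$ with its standard character, $\|T_{S,p^m}\|_\beta=\|T_{p^{-m}S}\|_\beta$. This is because averaging over cosets of $p^m\mathbf Z_p$ is a contraction on each $L^r$.

**Proof of Theorem 1.3.** The lower bound follows by testing on the two progressions, as in Section 4.

Let $N=\prod p^{m_p}$. By the Chinese remainder theorem, the operator is the tensor product of the operators $T_{b_pS,\,p^{m_p}}$, for certain integers $b_p$ prime to $p$. By Minkowski's integral inequality, norms from $L^r$ to $L^s$ with $r\le s$ are submultiplicative under tensor products. Thus
$$\|T_{S,N}\|_\beta\le\prod_{p\mid N}\|T_{b_pS,\,p^{m_p}}\|_\beta. \tag{5.3}$$

Apply Theorem 1.1 to each factor, using (H1) for $p>d$ and (H2) for the finitely many other primes. The constant then depends only on $d$. In computing $M_\beta^0(b_pp^{-m_p}S)$ one may assume that $t_i\ge p^{-m_p}$, since any pair with some $t_i=p^{-m_p}$ is split. So by the Chinese remainder theorem, the product of these numbers is $M$. Finally, $\prod_{p\mid N}Cm_p^2\le C_{d,\epsilon}N^\epsilon$. $\square$

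**Proof of Theorem 1.2.** A mixed coefficient of highest degree is independent of $a$, so each $N_a(S)$ is nonempty. Only finitely many polyhedra occur, so $h$ is well defined.

Let $\mathcal A$ be the family of sets $A$ of mixed multiindices of degree at most $\deg S$ for which $h\beta$ lies in the convex hull of the associated orthants. By the definition of $h$, the polynomials $\prod_{\alpha\in A}S_\alpha$, for $A\in\mathcal A$, have no common complex zero. By the Nullstellensatz, the ideal that they generate in $\mathbf Z[x]$ contains a positive integer $E$.

Hence for every $p$ and every $a\in\mathbf Z_p^n$ there is an $A\in\mathcal A$ such that
$$|S_\alpha(a)|_p\ge|E|_p\ge1/E\qquad\text{for all }\alpha\in A.$$
If $(a,t)$ is split for $bp^{-m}S$, then $t^\alpha\le Ep^{-m}$ for $\alpha\in A$. By (5.1), $M_\beta(bp^{-m}S)\le(Ep^{-m})^{1/h}$. Theorem 1.1 now gives a), and c) follows from a) and (5.3).

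For b), note that the set of $a$ with $h_\beta(S,a)=h$ is nonempty and constructible over $\mathbf Q$. So it contains an algebraic point. For infinitely many $p$, this point can be embedded in $\mathbf Z_p^n$. Take $\gamma$ as in (5.2), and take $m$ so that $m\gamma$ is integral. Then $t_i=p^{-m\gamma_i}$ gives a split pair for $p^{-m}S$ with $t^\beta=p^{-m/h}$. $\square$

**Proof of Theorem 1.4.** Take the cube so small that $|S_\alpha(a)|=|S_\alpha(0)|$ on it for every vertex $\alpha$ of $N_0(S)$, and so that $S$ becomes a restricted power series when the cube is rescaled to $\mathcal O^n$. Then (5.1) gives $M_\beta(\lambda S)\le C|\lambda|^{-1/h}$. By (5.2), the choice $t_i=c|\lambda|^{-\gamma_i}$ gives a split pair at the origin for a small $c$. The first assertion now follows from Theorem 1.1.

To remove the logarithm we follow the scheme of [PS]. Let $n=2$ and $\beta=(\frac12,\frac12)$. Put $\delta=h/2$ and $P=S_{xy}$. If $\delta=1$, then $P(0)\ne0$ and Lemma 2.3 b) applies. So assume $\delta>1$.

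By the Weierstrass and Newton–Puiseux theorems,
$$P=U(x,y)\,x^ay^b\prod_i(y-z_i(x)),\qquad z_i(x)=c_ix^{\mu_i}+\cdots.$$
Here $U(0)\ne0$, $c_i\ne0$, $\mu_i>0$, and the $z_i$ are convergent fractional power series over a finite extension of $K$.

Let $T_{jk}$ be the part of the operator where $|x|=q^{-j}$ and $|y|=q^{-k}$, and put $A=q^{-j-k}$. The quantity $|x^ay^b|\prod_i\max(|y|,|z_i(x)|)$ is comparable to $\max_\alpha|P_\alpha(0)|q^{-j\alpha_1-k\alpha_2}$, by multiplicativity of Gauss norms. Since $(\delta-1,\delta-1)$ lies in the Newton polygon of $P$, this quantity is at least $cA^{\delta-1}$. Put $L=|\lambda|A^\delta$.

Divide the support of $T_{jk}$ into boundedly many rectangles
$$x=x_0(1+\pi^\nu u),\qquad y=y_0(1+\pi^\nu v),\qquad u,v\in\mathcal O,$$
where $\nu$ is large and fixed. Let $F(u,v)=\lambda S(x,y)$, and let $T_F$ denote the corresponding operator on $L^2(\mathcal O)$. If the cube is small enough, then on fixing the fractional powers of $x_0$ we have
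$$z_i(x)=z_i(x_0)\big(1+\pi^\nu(\mu_iu+e_i(u))\big),\qquad e_i(0)=0,\quad\|e_i\|<|\mu_i|.$$

Call a root *close* if $|y_0-z_i(x_0)|<\epsilon|y_0|$. Here $\epsilon<1$ is chosen before $\nu$, and so small that all close roots have the same leading term. For a root that is not close, the constant term of $y-z_i(x)$ dominates its other terms and has size at least $\epsilon\max(|y|,|z_i(x)|)$. For a close root,
$$y-z_i(x)=y_0\pi^\nu(v-\zeta_i(u)),$$
where the linear coefficient of $\zeta_i$ has size $|\mu_i|$ and dominates its higher coefficients.

If there are no close roots, Lemma 2.3 b) gives
$$\|T_F\|\le C\min(1,L^{-1/2}). \tag{5.4}$$

Suppose that there are $s\ge1$ close roots, and put $\Theta=\min(1,\min_i|v-\zeta_i(u)|)$. Then $|F_{uv}|\ge cL\Theta^s$. For $\theta=1,q^{-1},q^{-2},\dots$, the set $\{\theta\le\Theta<q\theta\}$ is a union of squares of side $c'\theta$, on each of which the constant term of $F_{uv}$ dominates. Since $|\zeta_i(u)-\zeta_i(u')|=|\mu_i||u-u'|$, each row and column contains boundedly many of these squares. The set where $\Theta=0$ has measure zero. Using either the trivial bound or Lemma 2.3 b) on each square, we get
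$$\|T_F\|\le C\sum_\theta\min\big(\theta,(L\theta^s)^{-1/2}\big)\le C\min(1,L^{-1/(s+2)}). \tag{5.5}$$

We claim that $s+2\le2\delta$. Let $cx^\mu$ be the common leading term of the close roots, and let $P_E$ be the polynomial of the corresponding edge of the Newton polygon of $P$. Then $P_E(1,y)$ vanishes to order at least $s$ at $y=c$. By quasihomogeneity, $P_E(x,c)$ does so at $x=1$. Hence the edge has height and width at least $s$, and the whole polygon lies in $\alpha_1+\alpha_2\ge s$. Applying this to $(\delta-1,\delta-1)$ proves the claim.

It follows from (5.4) and (5.5) that in every case
$$\|T_{jk}\|\le CA^{1/2}L^{-1/(2\delta)}=C|\lambda|^{-1/h}.$$
Close roots occur only if $q^{-k}=|c_i|q^{-j\mu_i}$ for some $i$. Each $j$ and each $k$ belongs to boundedly many such pairs, so the sum of these $T_{jk}$ has norm at most $C|\lambda|^{-1/h}$.

The remaining $T_{jk}$ with $j+k=l$ have disjoint supports in both variables. By (5.4), their total over all $l$ has norm at most
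$$C\sum_l\min\big(q^{-l/2},\,|\lambda|^{-1/2}q^{l(\delta-1)/2}\big)\le C|\lambda|^{-1/(2\delta)},$$
where we have used $\delta>1$. $\square$

**Example.** Let $S=x^2y^2-xy$. Off the hyperbola $4xy=1$, the reduced polygon has the single vertex $(1,1)$. On the hyperbola its vertices are $(1,2)$ and $(2,1)$. So $h=3$ for $\beta=(\frac12,\frac12)$, and for every $N$
$$\Big|\sum_{x,y\bmod N}a_xb_y\,e^{2\pi i(x^2y^2-xy)/N}\Big|\le C_\epsilon N^{2/3+\epsilon}\Big(\sum|a_x|^2\Big)^{1/2}\Big(\sum|b_y|^2\Big)^{1/2}.$$
The exponent $2/3$ is best possible. For squarefree $N$, Theorem 2.1 and (5.3) improve it to $1/2$.
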